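\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Capa}{\operatorname{Cap}}

\begin{document}
\title[Onto Interpolating Sequences and Zero Sets]{Onto Interpolating Sequences and Zero Sets for the Dirichlet Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the onto interpolating sequences for the Dirichlet space, with no assumption on the associated measure. The condition involves a capacity whose test functions obey Harnack's inequality, and it can be checked by an explicit recursion on the dyadic tree. The same recursion characterizes the zero sets of the Dirichlet space. We deduce that separation and the weak simple condition alone imply onto interpolation, and we show that ordinary capacity does not suffice in general.
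\end{abstract}
\maketitle
\tableofcontents

\section{Overview}

\subsection{The Hardy Space}

For $a$ in the unit disk $\D$ let $\varphi_a(z)=(a-z)/(1-\bar az)$. In the Hardy space one quantity, the Blaschke sum $\sum_{w\in W}(1-|w|)$, governs both zeros and interpolation. A sequence $W$ is a zero set when its sum is finite. By the theorems of Carleson \cite{C58} and Shapiro and Shields \cite{SS61}, a hyperbolically separated sequence $Z$ is interpolating exactly when the sums of the sequences $\varphi_z(Z\setminus\{z\})$, $z\in Z$, are uniformly bounded. In this paper we find a quantity which does the same two jobs for the Dirichlet space.

\subsection{Onto Interpolating Sequences for the Dirichlet Space}

Let $dA=dx\,dy/\pi$. We write $D(f)=\int_\D|f'|^2dA$ for holomorphic $f$ and $D(u)=\int_\D|\nabla u|^2dA$ for real $u$. The Dirichlet space $B_2$ consists of the holomorphic $f$ with $\|f\|^2=|f(0)|^2+D(f)<\infty$. Let $\beta$ be the hyperbolic distance, with $\beta(0,z)=\log\frac{1+|z|}{1-|z|}$, and put $d(z)=1+\beta(0,z)$. The squared norm of the reproducing kernel at $z$ is comparable to $d(z)$.

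A sequence $Z$ of distinct points has the associated measure $\mu_Z=\sum_{z\in Z}d(z)^{-1}\delta_z$. It is \emph{onto interpolating} if every element of $\ell^2(\mu_Z)$ is the restriction of a function in $B_2$. Such a sequence is \emph{separated}: for some $\varepsilon\in(0,1)$,
\begin{equation}
\beta(z,w)\ge\varepsilon\,d(z)\qquad(z,w\in Z,\ z\ne w).\tag{Sep}\label{sep}
\end{equation}
The case in which restriction also maps $B_2$ into $\ell^2(\mu_Z)$ was settled by Bishop \cite{Bi} and Marshall and Sundberg \cite{MS}; see also B\"oe \cite{Bo}. In the general case Bishop reduced the problem to one about functions with prescribed zeros.

\begin{theorem}[\cite{Bi}]\label{bishop}
$Z$ is onto interpolating if and only if there are a constant $C$ and functions $f_z\in B_2$, $z\in Z$, with $f_z(z)=1$, $f_z=0$ on $Z\setminus\{z\}$, and $\|f_z\|^2\le C/d(z)$.
\end{theorem}

Published proofs are in \cite{Ch} and, for all complete Pick spaces, in \cite[Theorem 1.1]{CDH}. This is the only result on interpolation that our proofs use.

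To state the known geometric conditions we need a tree. Let $\mathcal T$ be the set of half-open dyadic arcs of the circle $\T$, with root $o=\T$. An arc $I$ has normalized length $|I|=2^{-\ell(I)}$, children $I_\pm$ and, if $I\ne o$, a parent $\hat I$. Set
\[
r_I=\frac{1-|I|}{1+|I|},\qquad S(I)=\{r\zeta:\zeta\in I,\ r_I\le r<1\},\qquad Q(I)=S(I)\setminus\big(S(I_+)\cup S(I_-)\big).
\]
The sets $Q(I)$ partition $\D$. We write $I(z)$ for the arc with $z\in Q(I(z))$, and $z_I$ for $r_I$ times the midpoint of $I$; thus $z_o=0$. Let $Z_I$ be the set of $w\in Z$ such that $I(w)\subsetneq I$ and no $w'\in Z$ has $I(w)\subsetneq I(w')\subsetneq I$. With $\mathcal T$ as the Bergman tree, the \emph{weak simple condition} of Arcozzi, Rochberg and Sawyer is
\begin{equation}
\sum_{w\in Z_I}\frac1{d(w)}\le\frac C{d(z_I)}\qquad(I\in\mathcal T).\tag{WeakSimp}\label{ws}
\end{equation}

\begin{theorem}[{\cite[Theorems A and B]{ARS}}]\label{ars}
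Suppose $Z$ satisfies \eqref{sep} and \eqref{ws}. If $\mu_Z$ is finite, or if $Z$ is tree-like, then $Z$ is onto interpolating.
\end{theorem}

Here tree-like means that a deeper point of $Z$ lying in a certain enlarged tent of $z\in Z$ must lie in the tent itself. That case gave the first onto interpolating sequences of infinite measure.

Chalmoukis then settled the case of finite measure. For $z\in Z$ and $\gamma<1$ he considers a condenser in $\D$. One plate is the hyperbolic unit disk about $z$. The other is the union of the boundary arcs under those other points $w\in Z$, $|w|\ge|z|$, which lie in the tent of size $(1-|z|)^\gamma$ at $z/|z|$. His \emph{capacitary condition} is that, for some $\gamma$, these condensers have capacity at most $C/d(z)$.

\begin{theorem}[\cite{Ch}]\label{chal}
If $\mu_Z$ is finite, then $Z$ is onto interpolating if and only if it satisfies \eqref{sep} and the capacitary condition.
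\end{theorem}

The obstacle to going further is that an onto interpolating sequence must be a zero set for $B_2$. This is automatic if $\mu_Z$ is finite, by a theorem of Shapiro and Shields \cite{SS62}, but not otherwise.

\subsection{Harnack Capacity}

Let $\mathcal H$ be the class of positive functions $u$ on $\D$ such that
\begin{equation}
u(w)^2\le e^{\beta(z,w)}u(z)^2\qquad(z,w\in\D).\tag{Harnack}\label{har}
\end{equation}
Equivalently, $u$ is locally Lipschitz and $(1-|z|^2)|\nabla u|\le u$ almost everywhere. For a point $a$ and a sequence $W$, repetitions allowed, we define the \emph{Harnack capacity}
\[
\Gamma(a,W)=\inf\Big\{D(u)+\sum_{w\in W}u(w)^2:\ u\in\mathcal H,\ u(a)=1\Big\}.
\]

Its counterpart on the tree can be computed. Let
\[
\Phi(t)=\begin{cases}\dfrac t{1+t},&0\le t\le\sqrt2-1,\\[2mm] \dfrac t2+\dfrac32-\sqrt2,&t\ge\sqrt2-1,\end{cases}
\]
and let $n_I=n_I(W)$ be the number of points of $W$ in $Q(I)$. For finite $W$ define $\kappa_I=\kappa_I(W)$ to be $0$ if $S(I)$ contains no point of $W$, and otherwise by
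\begin{equation}
\kappa_I=n_I+\Phi(\kappa_{I_+})+\Phi(\kappa_{I_-}).\tag{Rec}\label{rec}
\end{equation}
For infinite $W$ take the supremum over finite subsequences. We write $\kappa(W)=\kappa_o(W)$.

The first branch of $\Phi$, used for all $t$, gives the continued fraction for tree capacity found in \cite[Section 5]{ARS}; we denote the resulting quantities by $\Capa_I(W)$ and $\Capa(W)=\Capa_o(W)$. The function $t/2$ would give a dyadic Blaschke sum. So $\kappa$ behaves like a capacity where $W$ is sparse and like a Blaschke sum where $W$ is dense. Our main result is the following.

\begin{theorema}
For a sequence $Z$ of distinct points of $\D$, the following are equivalent.
\begin{enumerate}
\item $Z$ is onto interpolating for $B_2$.
\item There is a $C$ such that $\Gamma(z,Z\setminus\{z\})\le C/d(z)$ for all $z\in Z$.
\item There is a $C$ such that $\kappa\big(\varphi_z(Z\setminus\{z\})\big)\le C/d(z)$ for all $z\in Z$.
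\end{enumerate}
\end{theorema}

\subsection{Zero Sets}

The study of zero sets for $B_2$ goes back to Carleson \cite{C52} and Shapiro and Shields \cite{SS62}. Nagel, Rudin and Shapiro \cite{NRS} showed that no condition on the moduli alone improves on that of \cite{SS62}. Recently Borichev, El-Fallah and Kellay \cite{BEK} gave a necessary and sufficient condition in terms of the reproducing kernels of weighted Dirichlet spaces, the weights being built from the extremal functions of the initial segments of the sequence. The next theorem, on which Theorem A rests, gives one in terms of the numbers $n_I$ only.

\begin{theoremb}
For a sequence $W$ in $\D$, repetitions allowed, the following are equivalent.
\begin{enumerate}
\item Some $f\in B_2$, $f\not\equiv0$, vanishes on $W$ with at least the given multiplicities.
\item $\Gamma(0,W)<\infty$.
\item $\kappa(W)<\infty$.
\item $W$ is exactly the zero sequence of a bounded function in $B_2$.
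\end{enumerate}
Moreover there is an absolute constant $C$ such that, if $|w|\ge1/3$ for all $w\in W$,
\begin{equation}\label{twosided}
C^{-1}\kappa(W)\le\log\inf\{\|f\|^2:\ f(0)=1,\ f\text{ vanishes on }W\}\le C\kappa(W).
\end{equation}
\end{theoremb}

\subsection{Relations Between the Conditions}

Replacing $\kappa$ by ordinary capacity in Theorem A gives a discrete condition of the same kind as that of Chalmoukis:
\begin{equation}
\Capa\big(\varphi_z(Z\setminus\{z\})\big)\le C/d(z)\qquad(z\in Z).\tag{Cap}\label{cap}
\end{equation}

\begin{theoremc}
Let $Z$ be a sequence of distinct points of $\D$.
\begin{enumerate}
\item If $\sup_I\kappa_I(Z)<\infty$, then $Z$ is onto interpolating if and only if \eqref{cap} holds.
\item If $Z$ satisfies \eqref{sep}, and either $\mu_Z$ is finite or \eqref{ws} holds, then $\sup_I\kappa_I(Z)<\infty$.
\item If $Z$ satisfies \eqref{sep} and \eqref{ws}, then $Z$ is onto interpolating.
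\end{enumerate}
\end{theoremc}

Part (3) shows that neither of the extra hypotheses in Theorem \ref{ars} is needed. The extra hypothesis in Theorem \ref{chal}, on the other hand, cannot be dropped. We construct a separated zero set which satisfies the capacitary condition and \eqref{cap} but is not onto interpolating. We also construct an onto interpolating sequence with $\sup_I\kappa_I=\infty$.

\subsection{Contents}

Section 2 collects facts about the tree and the recursion. Theorems A and B are proved in Section 3 and Theorem C in Section 4. The examples are in Section 5. In Sections 2 and 3 the constants $C$, and those implied by $\lesssim$ and $\approx$, are absolute unless we say otherwise. Later they may depend on the constants in the hypotheses.

\section{Tree Capacities}

\subsection{Geometry}

We have $|I|\le1-r_I\le2|I|$ and $\beta(0,z_I)=\ell(I)\log2$, and the sets $Q(I)$ have uniformly bounded hyperbolic diameter. Writing $\ell(z)=\ell(I(z))$, we have $d(z)=\ell(z)\log2+O(1)$. Let $S^*(I)$ be the union of the boxes $S(I')$ with $|I'|=|I|$ and $I'$ equal or adjacent to $I$. Then $S^*(J)\subset S^*(I)$ when $J\subset I$, and
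\begin{gather}
|1-\bar z_Iz|\lesssim|I|,\qquad\beta(z,z_I)\le(\ell(z)-\ell(I))\log2+C\qquad(z\in S^*(I)),\label{in}\\
|1-\bar wz|\gtrsim|I|\qquad(w\in S(I),\ z\notin S^*(I)).\label{out}
\end{gather}
For $\zeta\in\T$ we call $\Omega(\zeta,\delta)=\{z\in\D:|z-\zeta|\le\delta\}$ a \emph{boundary disk} of radius $\delta$. It is covered by at most two boxes $S(J)$ which meet it and have $|J|\approx\min(\delta,1)$. If $\delta\le1/4$ we may take $\delta\le|J|<2\delta$.

\begin{lemma}\label{dist}
Let $a\in\D$.
\begin{enumerate}
\item If $a\notin S^*(I)$ and $b=\varphi_a(z_I)$, then $\varphi_a(S(I))\subset\Omega(b/|b|,C(1-|b|))$. Here $1-|b|\le2e^{-\beta(a,z_I)}$.
\item If $a\ne0$ and $|1-\bar aw|\ge\tau$, then $\varphi_a(w)\in\Omega(a/|a|,4(1-|a|)/\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $w\in S(I)$ we have $|w-z_I|\lesssim|I|\lesssim|1-\bar aw|$ by \eqref{out}. Hence $|1-\bar az_I|\lesssim|1-\bar aw|$ and
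\[
|\varphi_a(w)-b|=\frac{(1-|a|^2)|w-z_I|}{|1-\bar aw||1-\bar az_I|}\lesssim\frac{(1-|a|^2)(1-|z_I|^2)}{|1-\bar az_I|^2}=1-|b|^2.
\]
Part (2) follows from $\varphi_a(w)-a=-(1-|a|^2)w/(1-\bar aw)$ and $\tau\le2$.
\end{proof}

\subsection{The Recursion}

A direct computation shows that
\begin{equation}\label{min}
\Phi(t)=\min_{\rho\ge1/\sqrt2}\big\{(1-\rho)^2+\rho^2t\big\},\quad\text{attained at }\rho(t)=\max\Big\{\frac1{1+t},\frac1{\sqrt2}\Big\}.
\end{equation}
Thus $\Phi$ is increasing and concave, and $t/(1+t)\le\Phi(t)\le t$. It follows by induction that $\kappa_I$ and $\Capa_I$ are monotone and countably subadditive in $W$, and that $\Capa_I\le\kappa_I$. By monotone convergence \eqref{rec} holds for infinite $W$ as well. Put $\psi(t)=2\Phi(t)-t$. Then
\begin{equation}\label{psi}
\tfrac16\min(t,1)\le\psi(t)\le\min(t,1),\qquad1-\rho(t)\approx-\log\rho(t)\approx\min(t,1).
\end{equation}
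The function $1/\Phi(t)-1/t$ is continuous and positive, and equals $1$ near $0$. So for each $\Lambda$ there is an $M=M(\Lambda)\ge1$ with
\begin{equation}\label{M}
\Phi(t)\le\frac t{1+t/M}\qquad(0\le t\le\Lambda).
\end{equation}
The iterates $\Phi^m$, $m\ge1$, therefore satisfy
\begin{equation}\label{iter}
\max\Big\{\frac t{2^m},\frac t{1+mt}\Big\}\le\Phi^m(t)\le\frac t{2^m}+1,\qquad\text{and}\qquad\Phi^m(t)\le\frac{M(\Lambda)}m\ \text{ if }t\le\Lambda.
\end{equation}
If $W\subset S(J)$ and $J\subset I$, then $\kappa_I(W)=\Phi^{\ell(J)-\ell(I)}(\kappa_J(W))$. In the same way $\Capa(W)\le1/\ell(J)$. By subadditivity, if $W$ is covered by boundary disks of radii $\delta_j\le1/4$, then
\begin{equation}\label{cover}
\Capa(W)\lesssim\sum_j\frac1{\log(1/\delta_j)}.
\end{equation}

We can rewrite \eqref{rec} as $|I|\kappa_I=|I|n_I+\sum_\pm|I_\pm|\big(\kappa_{I_\pm}+\psi(\kappa_{I_\pm})\big)$. For finite $W$, iteration gives
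\begin{equation}\label{sum}
|I|\kappa_I=\sum_{J\subset I}n_J|J|+\sum_{J\subsetneq I}\psi(\kappa_J)|J|.
\end{equation}
Now let $W$ be arbitrary and let $\mathcal B$ be a finite family of arcs. If we stop the iteration on first reaching an arc outside $\mathcal B$, the terminal arcs are disjoint. Since $\psi\le1$ we obtain
\begin{equation}\label{stop}
\kappa_I\le\frac1{|I|}\sum_{J\in\mathcal B,\ J\subset I}(n_J+1)|J|+\sup_{J\notin\mathcal B}\kappa_J.
\end{equation}

Call a positive function $v$ on the dyadic subarcs of $I$ \emph{admissible} if $v(J)\ge v(\hat J)/\sqrt2$ for all $J\subsetneq I$, and set
\[
\mathcal E_I(v)=\sum_{J\subsetneq I}|v(J)-v(\hat J)|^2+\sum_{J\subset I}n_Jv(J)^2.
\]

\begin{lemma}\label{var}
Every admissible $v$ satisfies $\kappa_Iv(I)^2\le\mathcal E_I(v)$. Equality holds if $W$ is finite and $v(J)=\rho(\kappa_J)v(\hat J)$ for all $J\subsetneq I$.
\end{lemma}

\begin{proof}
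We may assume $W$ is finite. Both claims are clear if $S(I)$ contains no point of $W$. They pass from $I_\pm$ to $I$ by \eqref{min} and the identity
\[
\mathcal E_I(v)=n_Iv(I)^2+\sum_\pm\big(|v(I_\pm)-v(I)|^2+\mathcal E_{I_\pm}(v)\big).\qedhere
\]
\end{proof}

\section{Theorems A and B}

We will use two immediate properties of $\Gamma$:
\begin{equation}\label{inv}
\Gamma(\varphi_c(a),\varphi_c(W))=\Gamma(a,W),\qquad\Gamma(b,W)\le e^{\beta(a,b)}\Gamma(a,W).
\end{equation}

\subsection{From Holomorphic Functions to the Tree}

The first lemma is a form of Carleson's formula \cite{C60}. We include its short proof.

\begin{lemma}\label{carl}
Let $f\in B_2$, $f\not\equiv0$, vanish on $W$. Let $h$ be the Poisson integral of $|f|^2$ and let $u=\sqrt h$. Then $u\in\mathcal H$, $u\ge|f|$, and
\[
D(u)+\sum_{w\in W}u(w)^2\le D(f).
\]
\end{lemma}

\begin{proof}
The first two claims follow from Harnack's inequality and the subharmonicity of $|f|^2$. Suppose that $f$ is holomorphic on $\overline\D$ and has no zeros on $\T$. Since $h$ is harmonic and $h=|f|^2$ on $\T$, Green's formulas give
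\begin{gather*}
4\pi D(u)=\iint_\D\nabla\log h\cdot\nabla h\,dx\,dy=\int_\T\log|f|^2\,\partial_nh\,d\theta,\\
4\pi\sum_{f(w)=0}h(w)=\int_\T\big(h\,\partial_n\log|f|^2-\log|f|^2\,\partial_nh\big)\,d\theta,
\end{gather*}
zeros being counted with multiplicity. The two right sides add up to $\int_\T\partial_n|f|^2d\theta=4\pi D(f)$. In general, apply this to $f(rz)$ and let $r\uparrow1$, avoiding the moduli of the zeros. The dilations converge to $f$ in $H^2$, so the corresponding harmonic functions converge to $h$ locally uniformly, together with their gradients. Fatou's lemma finishes the proof.
\end{proof}

\begin{lemma}\label{disc}
For each $u\in\mathcal H$ there is an admissible $v$ on $\mathcal T$ such that $v(J)\approx u(z)$ for $z\in Q(J)$ and $\sum_{J\ne o}|v(J)-v(\hat J)|^2\lesssim D(u)$. Consequently, for all $I$ and $W$,
\begin{equation}\label{lower}
\kappa_I(W)\lesssim\Gamma(z_I,W).
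\end{equation}
\end{lemma}

\begin{proof}
Put $U(s,\theta)=u(\tanh(s/2)e^{i\theta})$, so that $s$ is the hyperbolic distance from $0$ and
\[
\pi D(u)=\iint\Big(U_s^2\sinh s+\frac{U_\theta^2}{\sinh s}\Big)\,ds\,d\theta.
\]
Identify arcs with intervals of values of $\theta$. With $s_J=\ell(J)\log2$, define
\[
v(J)=\int_1^2\inf_{\theta\in J}U(s_J+t,\theta)\,dt.
\]
By \eqref{har}, $U(s+\log2,\theta)\ge U(s,\theta)/\sqrt2$, and the infimum over a child is at least the infimum over its parent. So $v$ is admissible. Also by \eqref{har}, $v(J)\approx u$ on $Q(J)$.

Let $R_J=[s_J+1,s_J+3]\times J$. In the variables $s$ and $x=\theta/|J|$ this is a rectangle of fixed size. On it $\sinh s\approx1/|J|$, so $e_J=\iint_{R_J}(U_s^2+U_x^2)\,ds\,dx$ is comparable to the contribution of $R_J$ to $D(u)$. The rectangles have bounded overlap, and hence $\sum e_J\lesssim D(u)$.

Let $L$ be $J$ or a child of $J$. Then $R'=[s_L+1,s_L+2]\times L\subset R_J$. The number $v(L)$ differs from the mean of $U$ over $R'$ by at most $\iint_{R'}|U_x|\,ds\,dx\lesssim e_J^{1/2}$. By Poincar\'e's inequality that mean differs from the mean over $R_J$ by $O(e_J^{1/2})$. Thus $|v(J_\pm)-v(J)|^2\lesssim e_J$, which proves the first assertion. Lemma \ref{var} now gives \eqref{lower}.
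\end{proof}

\subsection{The Basic Construction}

We now go from the tree back to holomorphic functions. Damping a Blaschke product by an outer function is the classical way to produce smooth functions with prescribed zeros \cite{C52,TW}. The new point is that the recursion prescribes the right amount of damping at each vertex.

\begin{proposition}\label{con}
Let $R\in\mathcal T$ and $W\subset S(R)$, and suppose $K=\kappa_R(W)<\infty$. Then $W$ has a Blaschke product $B$, and there is a holomorphic function $F$ without zeros such that
\[
|F|\le1,\qquad|F(z_R)|\ge e^{-CK},\qquad D(BF)\le CK(1+K)^2.
\]
Consequently
\begin{equation}\label{upper}
\Gamma(z_R,W)\le CKe^{CK}.
\end{equation}
\end{proposition}

\begin{proof}
Applying \eqref{sum} to finite subsequences gives $\sum_W(1-|w|)\le2K|R|$, so $B$ exists. It suffices to construct $F$ for finite $W$. Indeed, we can then exhaust $W$ by finite subsequences and pass to a locally uniform limit. The limit has no zeros by Hurwitz's theorem, and the bound on $D(BF)$ persists by Fatou's lemma. So let $W$ be finite. Below, $J$ and $L$ denote dyadic subarcs of $R$.

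\emph{Step 1: the weights.} Set $v(R)=1$ and $\lambda_R=0$. For $J\subsetneq R$ set
\[
v(J)=\rho(\kappa_J)v(\hat J),\qquad\lambda_J=-\log\rho(\kappa_J).
\]
Only finitely many $\lambda_J$ are nonzero. We have $v(L)=\exp(-\sum_{J\supset L}\lambda_J)\le1$, and Lemma \ref{var} gives
\begin{equation}\label{en}
\kappa_Lv(L)^2=\mathcal E_L(v)\le\mathcal E_R(v)=K.
\end{equation}
Let $a_J=(n_J+\lambda_J)|J|$. By \eqref{psi} and \eqref{sum},
\begin{equation}\label{pack}
\sum_{J\subset L}a_J\lesssim\kappa_L|L|.
\end{equation}

\emph{Step 2: the function.} Let $g_J(z)=|J|/(1-\bar z_Jz)$. Since $\operatorname{Re}(1-\bar z_Jz)\ge|J|$, we have $\operatorname{Re}g_J\ge|J|^2/|1-\bar z_Jz|^2$. Thus $\operatorname{Re}g_J>0$ on $\D$, and by \eqref{in} there is an absolute $c_0>0$ with $\operatorname{Re}g_J\ge c_0$ on $S^*(J)$. Define
\[
F=\exp\Big(-\frac3{c_0}\sum_J\lambda_Jg_J\Big).
\]
Then $|F|\le1$. Since $S^*(L)\subset S^*(J)$ for $J\supset L$,
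\begin{equation}\label{damp}
|F|\le v(L)^3\quad\text{on }S^*(L).
\end{equation}
Also $|g_J(z_R)|\le|J|/|R|$, so \eqref{pack} gives $|F(z_R)|\ge e^{-CK}$.

\emph{Step 3: the derivative.} We have $|B'(z)|\le\sum_W(1-|w|^2)/|1-\bar wz|^2$, and $|1-\bar wz|\approx|1-\bar z_Jz|$ for $w\in Q(J)$. Therefore
\[
|(BF)'(z)|\lesssim|F(z)|\,G(z),\qquad G(z)=\sum_J\frac{a_J}{|1-\bar z_Jz|^2}.
\]
If $z\notin S^*(R)$, then \eqref{out} and $|z_J-z_R|\lesssim|R|$ give $|1-\bar z_Rz|\lesssim|1-\bar z_Jz|$. So $G(z)\lesssim K|R|/|1-\bar z_Rz|^2$, and the integral of $G^2$ over $\D\setminus S^*(R)$ is $O(K^2)$.

Now let $z\in S^*(R)$. Given $J$, let $L$ be the smallest arc containing $J$ for which $z\in S^*(L)$. Then $|1-\bar z_Jz|\gtrsim|L|$. This is clear if $L=J$, and otherwise it follows from \eqref{out} applied to the child of $L$ containing $J$. Grouping the terms of $G$ according to $L$ and using \eqref{pack} and \eqref{damp}, we get
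\[
|F(z)|\,G(z)\lesssim\sum_{L:\ z\in S^*(L)}\frac{b_L}{|L|},\qquad b_L=\kappa_Lv(L)^3.
\]
The sum involves at most three arcs of each length, and all have $|L|\ge(1-|z|)/2$. By the Cauchy--Schwarz inequality,
\[
|F(z)|^2G(z)^2\lesssim(1-|z|)^{-1/2}\sum_{L:\ z\in S^*(L)}b_L^2|L|^{-3/2}.
\]
Since $\int_{S^*(L)}(1-|z|)^{-1/2}dA\lesssim|L|^{3/2}$, we conclude that $D(BF)\lesssim K^2+\sum_Lb_L^2$.

\emph{Step 4: summation.} We have $b_R=K$. For $L\subsetneq R$, \eqref{en} and $v\le1$ give
\[
\kappa_Lv(L)^2\le\min(\kappa_L,K)\le(1+K)\min(\kappa_L,1).
\]
On the other hand \eqref{psi} gives
\[
v(\hat L)-v(L)=(1-\rho(\kappa_L))v(\hat L)\gtrsim\min(\kappa_L,1)\,v(L).
\]
Hence $b_L\lesssim(1+K)|v(L)-v(\hat L)|$, and
\[
\sum_Lb_L^2\lesssim K^2+(1+K)^2\mathcal E_R(v)\lesssim K(1+K)^2.
\]

Finally, for general $W$, apply Lemma \ref{carl} to $BF$. As $|BF|=|F|$ almost everywhere on $\T$, the resulting function $u$ satisfies $u(z_R)\ge|F(z_R)|$. Using $u/u(z_R)$ as a test function gives \eqref{upper}.
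\end{proof}

\subsection{Proof of Theorem B}

Lemma \ref{carl} shows that (1) implies (2), inequality \eqref{lower} shows that (2) implies (3), and Proposition \ref{con} with $R=o$ shows that (3) implies (4). Clearly (4) implies (1).

Suppose now that $|w|\ge1/3$ on $W$. If $K=\kappa(W)<\infty$, then $|B(0)|=\prod|w|\ge e^{-CK}$. So $f=BF/(B(0)F(0))$ satisfies
\[
\|f\|^2\le1+CK(1+K)^2e^{CK}\le e^{C'K}.
\]
This is the right half of \eqref{twosided}.

For the left half we may assume that $W$ is finite. Let $f\in B_2$ vanish on $W$, with $f(0)=1$, and put $E=D(f)$. We must show that $\kappa(W)\lesssim\log(1+E)$. Take $u$ and $v$ from Lemmas \ref{carl} and \ref{disc}. Then $\mathcal E_o(v)\lesssim E$ and $v(o)\gtrsim1$, so $\kappa(W)\lesssim E$. We may therefore assume $E\ge1$.

Let $\mathcal B=\{J:\kappa_J>1\}$, a finite family. By \eqref{stop},
\[
\kappa(W)\le\sum_Jn_J|J|+\sum_{J\in\mathcal B}|J|+1.
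\]
Let $\sigma$ be normalized arc length. Since $\int|f|^2d\sigma\le1+E$, Jensen's formula gives $\sum_Jn_J|J|\lesssim\sum_W\log(1/|w|)\le\frac12\log(1+E)$. For $J\in\mathcal B$, Lemma \ref{var} gives
\[
\frac1{|J|}\int_J|f|^2d\sigma\lesssim u(z_J)^2\approx v(J)^2\le\mathcal E_J(v).
\]
So the sum of these averages over the arcs of $\mathcal B$ of a given level $n$ is at most $C_1E$. At most $2^{n/2}$ of these arcs have average greater than $C_1E2^{-n/2}$. On at least half of each of the others, $|f|^2\le2C_1E2^{-n/2}$. Therefore
\begin{align*}
\sum_{J\in\mathcal B}|J|&\le\sum_{n\ge0}\Big(2^{-n/2}+2\,\sigma\{|f|^2\le2C_1E2^{-n/2}\}\Big)\\
&\lesssim1+\int_\T\log\frac{|f|^2+2C_1E}{|f|^2}\,d\sigma\le1+\log(1+E+2C_1E).
\end{align*}
The last step uses the concavity of the logarithm and $\int\log|f|^2d\sigma\ge\log|f(0)|^2=0$. This proves \eqref{twosided}.\qed

\begin{remark}
The classical criteria can be read off from the recursion. Subadditivity and $\kappa(\{w\})\approx1/d(w)$ give the theorem of Shapiro and Shields. By \eqref{sum} and $\psi\le1$, a Blaschke sequence is a zero set if the arcs $J$ with $S(J)\cap W\ne\emptyset$ have finite total length. This is the dyadic form of the condition $\int\log\operatorname{dist}(\zeta,W)\,d\sigma>-\infty$ of \cite{TW}.
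\end{remark}

\begin{remark}
Theorem B fails if $\beta$ in \eqref{har} is replaced by $s\beta$ with $s\ne1$. If $s>1$, the function $u^2=e^{-s\beta(0,\cdot)}$ would give finite capacity to $\{z_I:I\in\mathcal T\}$, which is not a Blaschke sequence. If $s<1$, finite capacity would force $\sum(1-|w|)^s<\infty$, whereas every Blaschke sequence on a radius is a zero set.
\end{remark}

\subsection{Proof of Theorem A}

If (1) holds, we apply Lemma \ref{carl} to the functions $f_z$ of Theorem \ref{bishop} and obtain (2). By \eqref{inv} and \eqref{lower},
\[
\kappa\big(\varphi_z(Z\setminus\{z\})\big)\lesssim\Gamma\big(0,\varphi_z(Z\setminus\{z\})\big)=\Gamma(z,Z\setminus\{z\}),
\]
so (2) implies (3).

Assume (3), with constant $C_0$. By Theorem B and the conformal invariance of $D$, each $Z\setminus\{z\}$ is exactly the zero sequence of some $f_z\in B_2$, and we normalize it by $f_z(z)=1$. In particular only finitely many $z\in Z$ have $d(z)\le C_0$.

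For the other $z$, the sequence $W=\varphi_z(Z\setminus\{z\})$ has $n_o(W)\le\kappa(W)<1$. So it misses $Q(o)=\{|w|<1/3\}$. By \eqref{twosided} we can choose $f_z$ so that
\[
D(f_z)\le2\big(e^{CC_0/d(z)}-1\big)\le C'/d(z).
\]
Fix $z_0\in Z$. For $z\ne z_0$ we have $f_z(z_0)=0$, and so $|f_z(0)|^2\le C(z_0)D(f_z)$. Hence $\sup_zd(z)\|f_z\|^2<\infty$, and Theorem \ref{bishop} gives (1).\qed

\section{Theorem C}

\subsection{Reduction to Ordinary Capacity}

We first show that the hypothesis in part (1) is conformally invariant.

\begin{lemma}\label{mob}
If $\kappa_I(Z)\le\Lambda$ for all $I$, then $\kappa_I(\varphi_a(Z))\le\Lambda'$ for all $I$ and all $a\in\D$, where $\Lambda'$ depends only on $\Lambda$.
\end{lemma}

\begin{proof}
Let $W=\varphi_a(Z)$, and recall that $\varphi_a$ is an involution. The set $\varphi_a(Q(I))$ has bounded hyperbolic diameter, so it meets a bounded number of the sets $Q(J)$. As $n_J(Z)\le\Lambda$, we get $n_I(W)\lesssim\Lambda$.

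Let $\mathcal B=\{I:a\in S^*(I)\}$. This family is finite and has at most three arcs of each length. Suppose $I\notin\mathcal B$ and put $b=\varphi_a(z_I)$. By Lemma \ref{dist}(1), $\varphi_a(S(I))\subset S(J_1)\cup S(J_2)$ for two arcs with $\beta(b,z_{J_i})\lesssim1$. Put $Z^i=Z\cap S(J_i)$. By subadditivity, \eqref{lower}, \eqref{inv} and \eqref{upper},
\[
\kappa_I(W)\le\sum_i\kappa_I(\varphi_a(Z^i))\lesssim\sum_i\Gamma(b,Z^i)\lesssim\sum_i\Gamma(z_{J_i},Z^i)\lesssim\Lambda e^{C\Lambda}.
\]
For $I\in\mathcal B$ the bound now follows from \eqref{stop}, because the arcs of $\mathcal B$ inside $I$ have total length at most $6|I|$.
\end{proof}

\begin{proof}[Proof of Theorem C(1)]
Necessity follows from Theorem A and $\Capa\le\kappa$. For sufficiency, let $W$ be a finite subset of $\varphi_z(Z\setminus\{z\})$. By Lemma \ref{mob}, $\kappa_I(W)\le\Lambda'$ for all $I$. With $M=M(\Lambda')$, inequality \eqref{M} gives
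\[
\frac{\kappa_I}M\le n_I+\sum_\pm\frac{\kappa_{I_\pm}/M}{1+\kappa_{I_\pm}/M}.
\]
By induction, $\kappa_I(W)\le M\Capa_I(W)$. Thus \eqref{cap} implies condition (3) of Theorem~A.
\end{proof}

\subsection{The Weak Simple Condition}

\begin{proof}[Proof of Theorem C(2)]
A separated sequence is locally finite. So, by \eqref{rec}, it is enough to bound $\kappa_I$ when $\ell(I)$ is large. Say that $w\in Z\cap S(I)$ is \emph{near} $I$ if $\ell(w)-\ell(I)<\varepsilon d(w)/4$. If two points $w,w'$ are near $I$ and $d(w)\ge d(w')$, then \eqref{sep} and \eqref{in} give $\varepsilon d(w)\le\varepsilon d(w)/2+C$. Hence, for large $\ell(I)$, at most one point is near $I$.

If $\mu_Z$ is finite, subadditivity and \eqref{iter} give
\[
\kappa_I\le\sum_{w\in Z\cap S(I)}\Phi^{\ell(w)-\ell(I)}(1)\le1+\frac{4M(1)}\varepsilon\,\mu_Z(\D).
\]

Suppose instead that \eqref{ws} holds. The truncations $\{w\in Z:\ell(w)\le N\}$ satisfy it with the same constant, so we may assume that $Z$ is finite, provided our bounds do not depend on $N$. Each point of $Z\cap S(I)$ lies in $Q(I)$ or in $S(I(w))$ for some $w\in Z_I$. Therefore
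\[
\kappa_I\le n_I+\sum_{w\in Z_I}\Phi^{\ell(w)-\ell(I)}(\kappa_{I(w)}).
\]
Assume that $\kappa_{I(w)}\le2$ for all $w\in Z_I$. By \eqref{iter} and \eqref{ws}, the points which are not near $I$ contribute at most
\[
\frac{4M(2)}\varepsilon\sum_{w\in Z_I}\frac1{d(w)}\le\frac C{d(z_I)}\le1,
\]
provided $\ell(I)$ is large. If $I=I(z)$ with $z\in Z$, then $z$ is the only near point, $n_I=1$, and $\kappa_I\le2$. Otherwise $n_I=0$, a near point contributes at most $2$, and $\kappa_I\le3$. Induction upward from level $N$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem C(3)]
By parts (1) and (2) it remains to verify \eqref{cap}. Each of the capacities in question is finite by Lemma \ref{mob}, so we may assume that $\ell(z)$ is large. Let $I_1$ be the ancestor of $I(z)$ of level $\lceil(1-\varepsilon/8)\ell(z)\rceil$, and let $I_2,I_3$ be its neighbors. By \eqref{out} and Lemma \ref{dist}(2), $\varphi_z$ maps $\D\setminus S^*(I_1)$ into a boundary disk of radius $C2^{-\varepsilon\ell(z)/8}$.

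Every $w\in Z\cap S^*(I_1)$ other than $z$ has $\ell(w)>\ell(z)$. Otherwise \eqref{in} would give $\beta(z,w)\le\varepsilon\ell(z)/4+C<\varepsilon d(z)$. These points are therefore covered by the boxes $S(I(w))$ with $w$ in
\[
X=\big(Z_{I_1}\cup Z_{I_2}\cup Z_{I_3}\cup Z_{I(z)}\big)\setminus\{z\},
\]
and $\sum_{w\in X}1/d(w)\lesssim1/d(z)$ by \eqref{ws}. For $w\in X$ we have $\ell(w)>\ell(z)$, so $z\notin S^*(I(w))$. By Lemma \ref{dist}(1) and \eqref{sep}, $\varphi_z(S(I(w)))$ lies in a boundary disk of radius $Ce^{-\varepsilon d(w)}$. Now \eqref{cover} gives
\[
\Capa\big(\varphi_z(Z\setminus\{z\})\big)\lesssim\frac1{d(z)}+\sum_{w\in X}\frac1{d(w)}\lesssim\frac1{d(z)}.\qedhere
\]
\end{proof}

\section{Relations Between Conditions}

\subsection{Separation Plus Capacity Does Not Imply Interpolation}

Fix a large $k_0$. For $k\ge k_0$ put
\[
p=2^k,\qquad m=2^p,\qquad q=2p+m,
\]
suppressing the dependence on $k$. The dyadic arcs $A_k=\{e^{2\pi it}:2^{-k}\le t<2^{1-k}\}$ are disjoint. Let $I_k$ be the arc of level $p$ containing the midpoint of $A_k$, let $x_k=z_{I_k}$, and choose an arc $J_k\subset I_k$ of level $2p$. For each of the $2^m$ arcs $L\subset J_k$ of level $q$, let $L'$ be the arc of level $3q$ containing the midpoint of $L$, and let $y_L=z_{L'}$. Let $Y_k$ be the set of these $2^m$ points, and define
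\[
Y=\bigcup_kY_k,\qquad Z=Y\cup\{x_k:k\ge k_0\}.
\]

\begin{proposition}
$Z$ is a zero set for $B_2$ and satisfies \eqref{sep}, \eqref{cap} and the capacitary condition of Theorem \ref{chal}. It is not onto interpolating.
\end{proposition}

\begin{proof}
By \eqref{iter}, $\kappa_L(Y_k)=\Phi^{2q}(1)$ lies between $1/(1+2q)$ and $1$. Passing from the arcs $L$ up to $J_k$ applies the map $t\mapsto2\Phi(t)=t+\psi(t)$ exactly $m$ times. By \eqref{psi}, this map multiplies $t$ by at least $7/6$ while $t\le1$, so $t$ exceeds $1$ after $O(\log q)=O(p)$ steps. From then on each step adds between $1/6$ and $1$. Using \eqref{iter} again, we find
\begin{equation}\label{ex}
\kappa_{J_k}(Y_k)\approx m=2^p,\qquad\kappa_{I_k}(Y_k)\approx1,\qquad\kappa(Y_k\cup\{x_k\})\lesssim1/p.
\end{equation}
The last bound is summable in $k$, so $Z$ is a zero set by Theorem B. The middle one and \eqref{lower} give $\Gamma(x_k,Z\setminus\{x_k\})\gtrsim1$. As $d(x_k)\to\infty$, Theorem A shows that $Z$ is not onto interpolating.

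If $y=y_L$, every other $w\in Z$ lies outside $S(L)$, and so $|1-\bar yw|\gtrsim2^{-q}$. By Lemma \ref{dist}(2),
\begin{equation}\label{small}
\varphi_y(Z\setminus\{y\})\subset\Omega(y/|y|,C2^{-2q}).
\end{equation}
In the same way $\varphi_{x_k}$ maps $\D\setminus S(A_k)$ into a boundary disk of radius $C2^{k-p}$. By Lemma \ref{dist}(1) it maps $S(J_k)$ into one of radius $C2^{-p}$. So for every $z\in Z$ the set $\varphi_z(Z\setminus\{z\})$ is covered by two boundary disks of radius $C(1-|z|)^{1/2}$. This gives \eqref{sep} and, by \eqref{cover}, also \eqref{cap}.

For the capacitary condition take $\gamma=1/2$. At $y_L$ the second plate is empty. At $x_k$ it lies in an arc of length $O(2^{-2p})$, whose image under $\varphi_{x_k}$ has length $O(2^{-p})$. So the condenser has capacity $O(1/p)$.
\end{proof}

\subsection{An Example Covered by Theorem A but not Theorem C}

\begin{proposition}
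$Y$ is onto interpolating and $\sup_I\kappa_I(Y)=\infty$. In particular $Y$ is not contained in any separated sequence which has finite measure or satisfies \eqref{ws}.
\end{proposition}

\begin{proof}
The supremum is infinite by \eqref{ex}, and the last assertion follows from Theorem C(2). Let $y=y_L\in Y_k$ and $W=\varphi_y(Y\setminus\{y\})$. By \eqref{small}, $W$ is covered by at most two boxes $S(J)$ with $\ell(J)=2q+O(1)$ and $\beta(y,z_J)\le q\log2+C$. Since $\varphi_y(0)=y$, \eqref{lower} and \eqref{inv} give
\[
\kappa_J(W)\lesssim\Gamma(z_J,W)\lesssim2^q\,\Gamma(y,W)\le2^q\,\Gamma(0,Y).
\]
Here $\Gamma(0,Y)<\infty$ because $Y$ is a zero set. By \eqref{iter}, $q$ applications of $\Phi$ reduce this bound to $O(1)$, and the remaining $q+O(1)$ applications reduce it to $O(1/q)$. Hence $\kappa(W)\lesssim1/q\approx1/d(y)$, and Theorem A applies.
\end{proof}

\end{document}
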